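# The Kähler–Ricci flow on manifolds of general type, by the classical maximum principle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tô proved that the normalized Kähler–Ricci flow on a manifold of general type has a unique viscosity solution for all time, and that it converges exponentially fast to the singular Kähler–Einstein metric. We give a short proof. Truncating a power series for the logarithm gives flows that are smooth on the whole manifold for all time and still satisfy the Aubin–Yau inequality. Their decreasing limit is the weak flow. The proof also shows that this flow is smooth on the ample locus.

## 1. Statement and background

Let $X$ be a compact connected Kähler manifold of dimension $n$. Write $dd^c=i\partial\bar\partial$, and normalize $c_1(K_X)$ to be the class of $-\mathrm{Ric}$. Fix Kähler forms $\omega_0$ and $\omega=\omega_0+dd^c\varphi_0$. Fix a smooth form $\theta\in c_1(K_X)$, and write $\theta=dd^c\log\mu$ with $\mu$ a smooth positive volume form. Put
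$$\theta_t=e^{-t}\omega_0+(1-e^{-t})\theta,\qquad \theta_\infty=\theta,\qquad V_t=\sup\{\psi\in \mathrm{PSH}(X,\theta_t):\psi\le0\}.$$
For $\omega(t)=\theta_t+dd^c\varphi_t$, the flow $\partial_t\omega(t)=-\mathrm{Ric}\,\omega(t)-\omega(t)$ starting at $\omega$ becomes
$$(\theta_t+dd^c\varphi)^n=e^{\dot\varphi+\varphi}\mu,\qquad \varphi|_{t=0}=\varphi_0. \tag{1}$$
Its classical solution on $X$ lives on a maximal interval $[0,T_{\max})$, which is finite unless $K_X$ is nef [TZ].

Fix $T\in(0,\infty]$ such that the class $\{\theta_T\}$ is big, and let $\Omega$ be its ample locus. **When $K_X$ is big, take $T=\infty$, so that $\Omega=\mathrm{Amp}(K_X)$.** By [Bo2, Theorem 3.17] there is a $\theta_T$-psh function $\rho$ such that $\theta_T+dd^c\rho$ dominates a Kähler form, $\rho$ is smooth on $\Omega$, and $\rho=-\infty$ on the proper analytic subset $X\setminus\Omega$.

### Viscosity solutions

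For a test function $q$, of class $C^1$ in time and $C^2$ in space, put
$$M(q)=\log\frac{(\theta_t+dd^cq)^n}{\mu}-\dot q-q$$
where $\theta_t+dd^cq>0$, and $M(q)=-\infty$ elsewhere. Consider real-valued functions on $[0,s)\times\Omega$.

- An upper semicontinuous $u$ is a *subsolution* if $M(q)\ge0$ at each point with $t>0$ where $q$ touches $u$ locally from above.
- A lower semicontinuous $v$ is a *supersolution* if $M(q)\le0$ at each point with $t>0$ where $q$ touches $v$ locally from below.
- A *viscosity solution* of (1) is both, equals $\varphi_0$ at $t=0$, and differs from $V_t$ by a bounded function on $[0,s']\times\Omega$ for every $s'<s$.

This is the notion of solution in [Tô]. There the subsolution inequality does not mention positivity of $\theta_t+dd^cq$, but applying it to $q+r|z|^2$ for all $r\ge0$ forces positivity. For smooth functions the viscosity inequalities are equivalent to the pointwise ones, since $M$ is monotone in $dd^cq$.

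**Theorem.** *There are $\theta_t$-psh functions $\varphi_t$ on $X$, for $0\le t<T$, with the following properties.*

*(a) On $[0,T)\times\Omega$ the function $\varphi$ is smooth, $\omega(t)$ is Kähler, and (1) holds.*

*(b) $V_t-C(1+t)\le\varphi_t\le V_t+C$ on $X$, for a constant $C$.*

*(c) $\varphi$ is the unique viscosity solution of (1) on $[0,s)\times\Omega$, for each $s\le T$. It equals the classical solution on $X$ for $t<\min(T,T_{\max})$.*

*(d) Suppose $T=\infty$, and let $\theta+dd^c\varphi_{KE}$ be the singular Kähler–Einstein metric. Then*
$$|\varphi_t-\varphi_{KE}|\le C(t+|\rho|)e^{-t}\quad\text{on }\Omega,\text{ for }t\ge1.$$
*Moreover, $\|\varphi_t-\varphi_{KE}\|_{C^m(Z)}=O(e^{-\gamma t})$ for every compact $Z\subset\Omega$, every $m$ and every $\gamma<1$.*

If $K_X$ is only pseudoeffective, every finite $T$ is allowed. Our construction of $\varphi$ does not depend on $T$. We therefore also obtain the conjecture of Boucksom and Tsuji [BT], as stated in the introduction of [Tô].

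**Corollary.** *If $K_X$ is pseudoeffective, there are closed positive currents $\omega(t)\in\{\theta_t\}$, $t\ge0$, with $\omega(0)=\omega$, which for each $T<\infty$ form a smooth normalized Kähler–Ricci flow on $[0,T)\times\mathrm{Amp}\{\theta_T\}$.*

### Previous results

Tsuji [Ts] and Tian–Zhang [TZ] treated the case where $K_X$ is big and nef. Song–Tian [ST] continued the flow through divisorial contractions and flips of projective varieties, using the minimal model program.

Tô's main theorem [Tô, Theorem A] concerns arbitrary big $K_X$. It asserts existence and uniqueness of the viscosity solution, continuity on the ample locus, agreement with the classical flow, and exponential convergence. His proof uses:

- a comparison principle between two semicontinuous functions, resting on the parabolic viscosity theory of [EGZ1, EGZ2];
- Perron's method, with barriers built from psh envelopes;
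- a family of degenerate elliptic Monge–Ampère equations in big classes, to get minimal singularities;
- a second Cauchy problem, to get convergence.

Dang [Da] proved the pluripotential analogue, including long-time existence for pseudoeffective $K_X$. He uses parabolic pluripotential theory, Perron envelopes, semiconcavity in time and balayage. Both proofs give potentials that are continuous on the ample locus.

The elliptic question of smoothness on the ample locus of a big, non-nef class was left open in [BEGZ]. It is the subject of the recent preprint [GM]. I do not use that work, have not compared its method with mine, and claim no priority for elliptic regularity.

### What is new

The case $T=\infty$ of the Theorem contains all of [Tô, Theorem A], and improves continuity and locally uniform convergence to smoothness and smooth convergence. None of the four tools listed above is used. (Tô's auxiliary Theorems B and C, on equations with merely continuous data, are neither needed nor reproved.)

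A non-nef class is not a limit of Kähler classes, and this is why smooth approximation is set aside in [Da]. We approximate the operator instead of the class. One maximum principle estimate then gives both the long-time existence of the approximations and their convergence. Since the limit is smooth, it serves as its own test function, and uniqueness becomes elementary.

The other ideas are classical. They are the Laplacian computation of Aubin and Yau [Au, Ya], Tsuji's use of $\rho$ as a barrier [Ts], and the estimate of $\dot\varphi$ in [TZ]. The convex combination in Lemma 3 is also used in [Tô]. Part (b) is related to Z. Zhang's result for nef classes [Zh].

### Results used without proof

Besides the existence of $\rho$, we use short-time existence for strictly parabolic scalar equations and two basic facts on quasi-psh functions. First, a $\theta_t$-psh function on $\Omega$ that is bounded above extends to a $\theta_t$-psh function on $X$. Second, an inequality between quasi-psh functions that holds almost everywhere holds everywhere. We also use the following.

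**(R) Interior regularity** (Evans–Krylov and Schauder; for the complex setting see [TWWY] and [Ch, §5]). Let $B\subset\mathbb C^n$ be a ball and $\mathcal K$ a compact convex set of Hermitian matrices. Let $G(z,A)$ be smooth near $\bar B\times\mathcal K$ and concave in $A$, with $\partial G/\partial A\ge cI>0$. Suppose that a smooth $u$ on $[0,r]\times B$ satisfies
$$\dot u+u=G(z,(u_{i\bar j})),\qquad (u_{i\bar j})\in\mathcal K.$$
Then each $C^m$ norm of $u$ on $[r/2,r]\times\frac12B$ is bounded in terms of $m,r,B,\mathcal K,c,\sup|u|$ and bounds for $G$ and its derivatives. (The term $u$ is harmless: $\dot u$ and $\Delta u$ are bounded, so $u$ has interior Hölder bounds.)

**(V) Volumes and the Kähler–Einstein metric** ([BEGZ, §1 and Theorem D], [Bo1]). Every positive current with minimal singularities in a big class has the same non-pluripolar Monge–Ampère mass. This mass, the volume, depends continuously on the class. When $K_X$ is big, $\varphi_{KE}$ is the unique $\theta$-psh function with
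$$\langle(\theta+dd^c\varphi_{KE})^n\rangle=e^{\varphi_{KE}}\mu,\qquad \int_Xe^{\varphi_{KE}}\mu=\mathrm{vol}\{\theta\}.$$
We use (V) only at the end of §6, to identify the limit.

## 2. The approximating flows

**Normalization.** Choose $\kappa\ge1$ such that $\beta=\kappa\omega$ satisfies $\beta-\mathrm{Ric}\,\omega>0$. For smooth $h$, subtracting $e^{-t}\varphi_0+(1-e^{-t})h$ from the unknown replaces $(\omega_0,\varphi_0,\theta,\mu)$ by $(\omega,0,\theta+dd^ch,e^h\mu)$. This leaves $\omega(t)$ unchanged, and changes $V_t$ and $\rho$ by uniformly bounded amounts. So we may assume
$$\omega_0=\omega,\qquad\varphi_0=0,\qquad\mu=\beta^n,\qquad\theta=-\mathrm{Ric}\,\omega.$$
The forms $\beta+\theta_t$ are then Kähler, uniformly for $t\in[0,\infty]$.

**Truncation.** Let $x_1,\dots,x_n$ be the eigenvalues of
$$g=\beta+\theta_t+dd^c\varphi$$
with respect to $\beta$. Equation (1) says that $\dot\varphi+\varphi=\sum_i\log(x_i-1)$. We truncate the expansion of $\log(x-1)$ at infinity:
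$$f_k(x)=\log x-\sum_{m=1}^k\frac1{m\,x^m},\qquad f_k'(x)=\sum_{m=1}^{k+1}x^{-m}\qquad(x>0).$$
Each $f_k$ is increasing and concave on all of $(0,\infty)$, and $f_k(0+)=-\infty$. Moreover,
$$f_{k+1}\le f_k\le\log,\qquad f_k(x)\downarrow\log(x-1)\ \text{ for }x\ge1,\qquad (x-1)f_k'(x)=1-x^{-k-1}\le1. \tag{2}$$
The $k$-th approximating flow is
$$\dot\varphi+\varphi=F:=\sum_if_k(x_i),\qquad g>0,\qquad\varphi|_{t=0}=0. \tag{3}$$
It requires only $g>0$, and not $\theta_t+dd^c\varphi>0$. So it meets no cohomological obstruction.

Write $f=f_k$. At a given point, take normal coordinates for $\beta$ in which $g$ is diagonal. For a $(1,1)$-form $\eta$ and a function $u$, put
$$\Lambda\eta=\sum_if'(x_i)\eta_{i\bar i},\qquad Lu=\Lambda(dd^cu),\qquad S=\sum_if'(x_i),\qquad\sigma=\sum_ix_i.$$
The operator $L$ is the linearization of $F$, and it is elliptic. Let $\Delta=\mathrm{tr}_\beta\,dd^c$.

**Lemma 1 (Aubin–Yau inequality).** *$F$ is a concave function of $g>0$. For every Kähler form $g$,*
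$$\Delta F\le\sigma\,(L\log\sigma+CS),$$
*where $C$ depends only on $\beta$.*

*Proof.* We have $F=\Phi(A)$, where $A=(g_{i\bar j})(\beta_{i\bar j})^{-1}$ and
$$\Phi(A)=\log\det A-\sum_{m=1}^k\frac1m\operatorname{tr}A^{-m},\qquad D\Phi(A)B=\sum_{m=1}^{k+1}\operatorname{tr}(A^{-m}B).$$
Differentiating again at $A=\mathrm{diag}(x_i)$ gives
$$D^2\Phi(B,B')=-\sum_{i,j}c_{ij}B_{ij}B'_{ji},\qquad c_{ij}=\sum_{\substack{p,q\ge1\\p+q\le k+2}}x_i^{-p}x_j^{-q}\ \ge\ \frac{f'(x_i)}{x_j}.$$
The inequality comes from keeping only the terms with $q=1$. In particular, $F$ is concave.

Put $R_{ip}=-\beta_{i\bar ip\bar p}$. These are bisectional curvatures of $\beta$, so they are bounded and symmetric in $i,p$. At the chosen point,
$$\Delta F=\sum_{i,p}f'(x_i)(g_{i\bar ip\bar p}+R_{ip}x_i)-\sum_{i,j,p}c_{ij}|g_{i\bar jp}|^2,$$
$$L\sigma=\sum_{i,p}f'(x_i)(g_{p\bar pi\bar i}+R_{ip}x_p).$$
Since $g$ is closed, $g_{i\bar ip\bar p}=g_{p\bar pi\bar i}$ and $g_{i\bar jj}=g_{j\bar ji}$. Subtracting, and keeping only the third-order terms with $p=j$, we get
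$$\Delta F-L\sigma\le C\sigma S-\sum_if'(x_i)\sum_j\frac{|g_{j\bar ji}|^2}{x_j}\le C\sigma S-\frac1\sigma\sum_if'(x_i)|\sigma_i|^2.$$
The last step is the Cauchy–Schwarz inequality for $\sigma_i=\sum_jg_{j\bar ji}$. The lemma follows because $\sigma L\log\sigma=L\sigma-\sigma^{-1}\sum_if'(x_i)|\sigma_i|^2$. ∎

We record three facts about a smooth solution of (3). At a spatial maximum of $\varphi$ we have $g\le\beta+\theta_t$, so $F\le C_0$ there, with $C_0\ge0$ independent of $k$ and $t$. At $t=0$ all $x_i$ equal $1+1/\kappa$. The maximum principle, (2), and differentiation of (3) therefore give, respectively,
$$\varphi\le C_0(1-e^{-t}),\qquad\dot\varphi|_{t=0}\ge-n\log\kappa,\qquad(\partial_t+1-L)\dot\varphi=\Lambda\dot\theta_t. \tag{4}$$

## 3. The a priori estimate

**Lemma 2.** *Let $\varphi$ be a smooth solution of (3) on $[0,s]\times X$. Let $U\subset X$ be open, and let $w\le0$ be a smooth function on $[0,s]\times U$ whose superlevel sets $\{w\ge-N\}$ are compact. Suppose that, for some $b,\varepsilon>0$,*
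$$\beta+\theta_t+dd^cw\ge(b+\varepsilon)\beta,\qquad\dot w+w\le nf_k(b).$$
*Then, on $[0,s]\times U$ and for all $i$,*
$$\varphi\ge w,\qquad -C(1-w)\le f_k(x_i)\le\log x_i\le C(1-w).$$
*The constant $C$ depends only on $\omega,\beta,b,\varepsilon$ and a lower bound for $f_k(b)$.*

*Proof.* Put $P=\partial_t+1-L$. If a function $H$ attains a positive maximum over $[0,s]\times U$ at a point with $t>0$, then $PH>0$ at that point.

By concavity, $D(x)=f(x)+f'(x)(b-x)-f(b)$ is nonnegative. Put
$$E=\sum_iD(x_i)+\varepsilon S>0.$$
The equation and the hypotheses on $w$ give
$$P(\varphi-w)=F+\Lambda(\beta+\theta_t+dd^cw-g)-\dot w-w\ \ge\ E. \tag{5}$$
The function $w-\varphi$ has compact superlevel sets and is nonpositive at $t=0$. By (5) it cannot have a positive maximum. Hence $\varphi\ge w$.

We claim that both $Q=-\dot\varphi$ and $Q=\log\sigma$ satisfy
$$Q\le C_1(1+E),\qquad PQ\le C_1(1+E). \tag{6}$$
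In both cases we use $S\le E/\varepsilon$.

*The case $Q=-\dot\varphi$.* From $D\ge0$ we get $-f(x_i)\le bf'(x_i)-f(b)$. Hence $Q=\varphi-F\le C_0+bS-nf(b)$. Also $PQ\le CS$ by (4).

*The case $Q=\log\sigma$.* For $x\ge2$, (2) gives $f(x)\ge\log x-1$ and $xf'(x)\le2$. So $D(x)\ge\log x-3-\log b$ for $x\ge 2$, and therefore $Q\le E+C$. Applying $\Delta$ to (3) gives
$$\dot\sigma+\sigma=\Delta F+\mathrm{tr}_\beta(\beta+\theta).$$
Since $1/\sigma\le1/x_1\le S$, Lemma 1 yields $(\partial_t-L)Q\le CS$. Thus $PQ\le CS+E+C$, and (6) is proved.

For either choice of $Q$, put $H=Q-(C_1+1)(\varphi-w)$. Then $H\le Q$, and $PH\le C_1-E$ by (5) and (6). The function $H$ has compact superlevel sets, so it attains its maximum. At $t=0$ we have $H\le Q\le C$, by (4) and the initial value of $\sigma$. At a positive maximum with $t>0$ we have $E\le C_1$, so $H\le Q\le C_1(1+C_1)$.

Thus $H\le C$ everywhere. Since $\varphi\le C_0$, both $-\dot\varphi$ and $\log\sigma$ are at most $C(1-w)$. Finally,
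$$f(x_i)=\dot\varphi+\varphi-\sum_{j\ne i}f(x_j)\ge\dot\varphi+w-(n-1)\log\sigma\ge-C(1-w).\qquad∎$$

## 4. Existence and smoothness

We apply Lemma 2 twice. To use (R), work in small coordinate balls and add to $\varphi$ a local potential $h_1+e^{-t}h_2$ of $\beta+\theta_t$. Then (3) takes the form required in (R), with $G(z,A)=\Phi(A\beta(z)^{-1})+h_1(z)$.

### Each approximating flow exists for all time

Fix $k$. Choose $b=\varepsilon>0$ with $\beta+\theta_t\ge2b\beta$ for all $t$. Apply Lemma 2 with $U=X$ and the constant $w=\min(0,nf_k(b))$.

As long as the solution exists, it is uniformly bounded. Its eigenvalues stay in a fixed compact subset of $(0,\infty)$, because $f_k(0+)=-\infty$. By (R), all derivatives stay bounded up to any finite time, so the solution can be continued. Thus (3) has a smooth solution $\varphi^k$ on $[0,\infty)\times X$.

Since $f_{k+1}\le f_k$, the maximum principle gives $\varphi^{k+1}\le\varphi^k$. From now on, put
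$$\varphi=\lim_{k\to\infty}\varphi^k.$$
This definition does not involve $T$.

### Estimates independent of $k$

For $0<s\le\infty$, put $a_s(t)=(1-e^{-t})/(1-e^{-s})$. For $0\le t\le s$ we have
$$0\le a_s\le1,\qquad\theta_t=(1-a_s)\omega+a_s\theta_s,\qquad\dot a_s+a_s\ge1. \tag{7}$$

Choose $\varepsilon\in(0,1)$ such that $\omega\ge3\varepsilon\beta$ and $\theta_T+dd^c\rho\ge3\varepsilon\beta$. Subtract a constant from $\rho$ so that $\rho\le n\log\varepsilon$. Take any $\delta>0$ with $\delta\theta_T\le\varepsilon\beta$, and put
$$w=(a_T+\delta)\rho.$$
Since $\delta\,dd^c\rho\ge-\varepsilon\beta$, (7) gives
$$\theta_t+dd^cw\ge2\varepsilon\beta,\qquad\dot w+w\le\rho\le n\log\varepsilon\qquad\text{on }[0,T)\times\Omega. \tag{8}$$
By (2), $f_k(1+\varepsilon)\ge\log\varepsilon$ for every $k$. So Lemma 2 applies with $U=\Omega$ and $b=1+\varepsilon$, and **its constant is independent of $k$ and of $s<T$**.

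In particular $\varphi^k\ge w$. This holds for all small $\delta$, so with (4) we get
$$a_T\rho\le\varphi\le\varphi^k\le C_0(1-e^{-t})\qquad\text{on }[0,T)\times\Omega. \tag{9}$$

Now fix $\delta$, and let $Z\subset\Omega$ be compact. On $[0,T)\times Z$ the eigenvalues of the $k$-th flow satisfy $x_i\le C_Z$ and $f_k(x_i)\ge-C_Z$. Since $f_k(1)\to-\infty$, there are $k_0$ and $c>0$ with $f_{k_0}(1+c)<-C_Z$. For $k\ge k_0$ we have $f_k\le f_{k_0}$, and hence
$$1+c\le x_i\le C_Z\qquad\text{on }[0,T)\times Z.$$

Near matrices with spectrum in $(1,\infty)$, the holomorphic functions $\Phi=\Phi_k$ converge locally uniformly to $\log\det(A-I)$. They therefore converge with all derivatives. Also $f_k'(x)\ge1/x$. So (R) bounds all derivatives of $\varphi^k$ on compact subsets of $(0,T)\times\Omega$, independently of large $k$. When $T=\infty$, these bounds are also uniform for $t\ge1$.

It follows that $\varphi^k\to\varphi$ in $C^\infty_{\rm loc}((0,T)\times\Omega)$. On this set $\omega(t)>0$ and (1) holds. By (9), $\varphi$ is continuous on $[0,T)\times\Omega$, with initial value $0$.

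Each $\varphi_t$ is a decreasing limit of $(\beta+\theta_t)$-psh functions, so it is quasi-psh on $X$. It is $\theta_t$-psh on $\Omega$, and hence on $X$. This proves (a), except for smoothness at $t=0$, which will follow from (c).

## 5. Minimal singularities and uniqueness

We need comparison only when one of the two functions is smooth.

**Lemma 3.** *Let $s<T$. Let $u$ be a subsolution and $v$ a supersolution on $[0,s)\times\Omega$, one of them smooth for $t>0$. Suppose that $u\le v$ at $t=0$, and that $\max(u,a_T\rho)\le v+C$ for some $C\ge0$. Then $u\le v$.*

*Proof.* Put $W=w-C-1/(s-t)$, with $w$ as in (8). Then
$$M(W)\ge0,\qquad W-v\le\delta\rho-\frac1{s-t}.$$
Fix $\lambda\in(0,1)$. The upper semicontinuous function $(1-\lambda)u+\lambda W-v$ is negative at $t=0$ and has compact superlevel sets. Suppose its maximum $m$ is positive. It is then attained at a point with $t>0$.

If $u$ is smooth, put $p=u$. Otherwise put $q=v$. Define the other function of the pair $p,q$ by
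$$q=(1-\lambda)p+\lambda W-m.$$
At the maximum point, $p$ touches $u$ from above and $q$ touches $v$ from below. Concavity of $\log\det$ gives
$$0\ge M(q)\ge(1-\lambda)M(p)+\lambda M(W)+m>0,$$
a contradiction. So $m\le0$. Let $\lambda\to0$. ∎

**Proof of (b).** The upper bound holds because $\varphi_t-C_0$ is $\theta_t$-psh and nonpositive. In particular, $V_t$ is locally bounded on $\Omega$.

For the lower bound, fix $0<s<T$. On $[0,s)\times\Omega$ put
$$u=a_s(t)V_s+c(t),\qquad\text{where}\quad\dot c+c=n\log\frac{1-a_s}{\kappa},\quad c(0)=0.$$
Suppose $p$ touches $u$ from above at a point with $t>0$. Since $a_sV_s$ is $a_s\theta_s$-psh, we have $a_s\theta_s+dd^cp\ge0$ at that point. Since $u$ is differentiable in $t$, we also have $\dot p=\dot u$ there. By (7) and $V_s\le0$,
$$\theta_t+dd^cp\ge(1-a_s)\omega=\frac{1-a_s}\kappa\,\beta,\qquad\dot p+p\le\dot c+c.$$
Thus $M(p)\ge0$, and $u$ is a subsolution. Note that $u\le0$, and $u=0$ at $t=0$.

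Each $\varphi^k$ is smooth and bounded on $[0,s]\times X$. It is a supersolution, since $f_k(x)\ge\log(x-1)$ for $x>1$. Lemma 3 gives $u\le\varphi^k$. Letting $t\to s$ and then $k\to\infty$, we obtain $\varphi_s\ge V_s+c(s)$ on $\Omega$, and hence on $X$. Finally, $1-a_s(t)\ge e^{-t}-e^{-s}\ge e^{-s}(s-t)$, so
$$c(s)=n\int_0^se^{t-s}\log\frac{1-a_s(t)}\kappa\,dt\ \ge\ -n(s+\log\kappa+1).\qquad∎$$

**Proof of (c).** By §4 and (b), $\varphi$ is a viscosity solution. Let $\psi$ be another one. On compact time intervals $\varphi-\psi$ is bounded, and $a_T\rho\le\varphi$ by (9). Lemma 3 applies to both $(\psi,\varphi)$ and $(\varphi,\psi)$. So $\psi=\varphi$ on $\Omega$.

Now let $\psi$ be the classical solution. It is bounded on $[0,s]\times X$ for $s<T_{\max}$, and so is $V_t$, because $\psi_t-\sup_X\psi_t\le V_t\le0$. Thus $\psi$ is a viscosity solution. It equals $\varphi$ on $\Omega$, and hence on $X$. This also completes (a) and proves the Corollary. ∎

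## 6. Convergence

We prove (d), so $T=\infty$. We first work with the smooth flows $\varphi^k$ on $X$. Put $\Box=\partial_t-L$ and $Y=\dot\varphi^k+\varphi^k+nt$. We have $e^t\dot\theta_t=\theta-\omega$ and $\dot\theta_t+\theta_t=\theta$. So (4) and (2) give
$$\Box(e^t\dot\varphi^k)=\Lambda(\theta-\omega),\qquad\Box Y=\Lambda\theta+n-\sum_i(x_i-1)f_k'(x_i)\ge\Lambda\theta.$$

*Upper bound.* The function $e^t\dot\varphi^k-Y$ vanishes at $t=0$, and $\Box(e^t\dot\varphi^k-Y)\le-\Lambda\omega<0$. It is therefore nonpositive, which gives
$$(e^t-1)\dot\varphi^k\le C_0+nt.$$

*Lower bound.* Choose $N>0$ with $(N+1)(\theta+dd^c\rho)>\omega$ on $\Omega$, and put $H=e^t\dot\varphi^k+NY-(N+1)\rho$. Then
$$\Box H\ge\Lambda\big((N+1)(\theta+dd^c\rho)-\omega\big)>0.$$
On bounded time intervals, $H\to+\infty$ at $\partial\Omega$. So its minimum is attained at $t=0$, where $H\ge-(N+1)n\log\kappa$ by (4). Hence
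$$(e^t+N)\dot\varphi^k\ge(N+1)(\rho-n\log\kappa)-N(C_0+nt).$$

*The limit.* Letting $k\to\infty$ gives
$$-C(t+|\rho|)e^{-t}\le\dot\varphi\le Cte^{-t}\qquad\text{on }[1,\infty)\times\Omega. \tag{10}$$
Integrating in $t$, we see that $\varphi_t$ has a limit $\varphi_\infty$ on $\Omega$, with
$$|\varphi_t-\varphi_\infty|\le C(t+|\rho|)e^{-t}.$$
By §4, all derivatives of $\varphi_t$ are locally bounded on $\Omega$, uniformly for $t\ge1$. Interpolation gives convergence in $C^m(Z)$ at the rate $e^{-\gamma t}$, for every $\gamma<1$.

Passing to the limit in (1) yields $(\theta+dd^c\varphi_\infty)^n=e^{\varphi_\infty}\mu$ on $\Omega$. Since $\varphi_\infty\le C_0$, it extends to a $\theta$-psh function on $X$. As $X\setminus\Omega$ is pluripolar, its non-pluripolar Monge–Ampère measure is $e^{\varphi_\infty}\mu$.

It remains to compute the mass. By (9) and (10), $\dot\varphi+\varphi$ is bounded above for $t\ge1$. By (b), each $\varphi_t$ has minimal singularities. Dominated convergence and (V) give
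$$\int_Xe^{\varphi_\infty}\mu=\lim_{t\to\infty}\int_\Omega\omega(t)^n=\lim_{t\to\infty}\mathrm{vol}\{\theta_t\}=\mathrm{vol}\{\theta\}.$$
Therefore $\varphi_\infty=\varphi_{KE}$. This completes the proof of the Theorem. ∎

**Remark (continuous initial data).** Existence, uniqueness, continuity and exponential convergence also hold when $\varphi_0$ is only continuous and $\omega_0$-psh. By Richberg's approximation theorem, $\varphi_0$ is a uniform limit of Kähler potentials. Let $\psi^j$ be the solutions starting from them. Adding a multiple of $e^{-t}$ preserves the equation, so Lemma 3 gives
$$|\psi^j-\psi|\le e^{-t}\sup_X|\psi^j_0-\psi_0|$$
for every viscosity solution $\psi$ with initial value $\psi_0\in C^0(X)$. Taking $\psi=\psi^l$ shows that $(\psi^j)$ converges uniformly. Its limit is a continuous viscosity solution, because viscosity inequalities pass to uniform limits. The same inequality gives uniqueness and the first estimate in (d).
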